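\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Cl}{Cl}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
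\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Fermat's Last Theorem over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$]{Large exponents and Wieferich primes in Fermat's Last Theorem over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11D41; Secondary: 11F80, 11R18}

\begin{document}

\begin{abstract}
We prove Fermat's Last Theorem over $\Q(\sqrt{17})$ for all sufficiently large prime exponents. The proof supplements the Frey curve with a hypergeometric Galois representation of rank three, whose reduction modulo the exponent is unramified at $2$. We also show that over both $\Q(\sqrt5)$ and $\Q(\sqrt{17})$ the theorem holds for every prime $p\ge5$ with $2^{p-1}\not\equiv1\pmod{p^2}$, and deduce it for all primes $5\le p<6.7\times10^{15}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

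The method by which Wiles and Taylor--Wiles \cite{Wiles,TW} settled the equation
\begin{equation}\label{fermat}
x^p+y^p+z^p=0
\end{equation}
over $\Q$ has been carried over to many real quadratic fields $K=\Q(\sqrt d)$. Freitas and Siksek \cite{FS1} treated all exponents $p\ge5$ for squarefree $3\le d\le23$ other than $5$ and $17$. They also treated all large $p$ for a set of $d$ of density $5/6$ \cite{FS2}, and Freitas and Kraus \cite{FK} have recently raised this density to $1$. These theorems do not reach $d=5$ or $d=17$, where level lowering ends at an elliptic curve which is itself of Frey type.

For these two fields, Chen, Efemwonkieke and Sun \cite{CES} used quadratic reciprocity to exclude congruence classes of exponents. Over $\Q(\sqrt5)$ they exclude $p\equiv5,7\pmod 8$ and $p\equiv19,41\pmod{48}$; Kraus \cite{Kraus} had earlier excluded $5\le p<10^7$. Over $\Q(\sqrt{17})$, their result and that of \cite{FS1} together exclude all $p\ge5$ with $p\not\equiv1\pmod8$. Our results involve no congruence condition on $p$.

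Call a solution $(a,b,c)\in K^3$ of \eqref{fermat} non-trivial if $abc\ne0$. Both fields have class number one, so we always scale it so that $a,b,c$ are pairwise coprime elements of $\calO_K$.

\begin{theorem}\label{main-W}
Let $p\ge5$ be a prime with $2^{p-1}\not\equiv1\pmod{p^2}$. Then \eqref{fermat} has no non-trivial solution over $\Q(\sqrt5)$ or over $\Q(\sqrt{17})$.
\end{theorem}

The primes with $2^{p-1}\equiv1\pmod{p^2}$ are the Wieferich primes. The only ones below $6.7\times10^{15}$ are $1093$ and $3511$ \cite{DK}. These are $5$ and $7$ modulo $8$, so \cite{CES} covers them.

\begin{corollary}
Equation \eqref{fermat} has no non-trivial solution over $\Q(\sqrt5)$ or over $\Q(\sqrt{17})$ for any prime $5\le p<6.7\times10^{15}$.
\end{corollary}

Our main result is the asymptotic Fermat's Last Theorem for $d=17$.

\begin{theorem}\label{main-17}
There is a constant $B$ such that \eqref{fermat} has no non-trivial solution over $\Q(\sqrt{17})$ for any prime $p>B$.
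\end{theorem}

We have not computed $B$, and we do not obtain every $p\ge5$ over either field. The last section says what is left.

For Theorem~\ref{main-W} we use the Frey curve to control a solution at $2$ and at $p$, and then apply the $p$th power reciprocity law. Over $\Q(\sqrt5)$ one configuration survives, and a class number estimate removes it.

For Theorem~\ref{main-17} we attach to $\lambda=-a^p/b^p$ a three-dimensional piece of the cohomology of the surface
\begin{equation}\label{surface}
y^3=(1-x_1)(1-x_2)(1-x_3)\ne0,\qquad x_1x_2x_3=\lambda .
\end{equation}
The Legendre family is bad at $2$, whereas this family is bad at $3$. Both primes above $2$ divide $abc$, and they now disappear from the level modulo $p$, just as the odd primes dividing $abc$ do for the Frey curve. For large $p$ the resulting congruence violates the Ramanujan bound. Most of the work goes into proving that the representation is automorphic over a fixed field. The Frey curve is still needed, to prove irreducibility modulo $p$.

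\section{Acknowledgements}

Several ideas are borrowed. The route from reciprocity to Wieferich's criterion is Furtw\"angler's, and the logarithmic derivatives of Section~\ref{sec-cyc} are Kummer's; see \cite{Rib}. Elementary bounds for relative class numbers of the kind used there go back to Carlitz. Hypergeometric Frey representations in rank two, and the use of congruences between them, are due to Darmon \cite{Dar}. Section~\ref{sec-aut} adapts Wiles' switch of primes, following the use of hypergeometric families in \cite{HSBT} and the $2$--$3$ switch of \cite{BCGP}. The use of real places to control a dual Selmer group at $2$ is due to Thorne \cite{Th17}.

\section{Proof of Theorem~\ref{main-W}}

Let $K=\Q(\sqrt d)$ with $d\in\{5,17\}$, and write $\sigma$, $\Tr$ and $N$ for its non-trivial automorphism, trace and norm. Let $(a,b,c)$ be a non-trivial solution with $p\ge5$ prime, and put
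\[
E_0:Y^2=X(X-a^p)(X+b^p).
\]

\begin{proposition}\label{known}
If $d=5$, then $p>10^7$ and $2\nmid abc$. If $d=17$, then $p\equiv1\pmod 8$. In both cases, after normalizing $(a,b,c)$, the representation $\rhobar_{E_0,p}$ is irreducible and isomorphic to $\rhobar_{E,p}$, where $E/K$ has full $2$-torsion and good reduction outside $2$. For $d=17$,
\[
E:Y^2=X\bigl(X-(4-\sqrt{17})\bigr)\Bigl(X+\frac{-13+5\sqrt{17}}2\Bigr),
\]
and $E$ corresponds to the only Hilbert newform $f$ of weight $2$, trivial character and level $2\calO_K$.
\end{proposition}
\begin{proof}
See \cite{Kraus} and \cite[\S\S1, 3, 5]{CES}.
\end{proof}

\begin{lemma}\label{twelve}
Let $d=17$. Then $a_\Fq(E)\equiv N\Fq+1\pmod{12}$ for all $\Fq\nmid6$, and $p\ne17$.
\end{lemma}
\begin{proof}
The point $\bigl((21-5\sqrt{17})/2,\,16-4\sqrt{17}\bigr)$ of $E$ has order $3$, which gives the congruence. Suppose $p=17$, and let $\Fq$ have norm $137$. The $17$th powers in $\F_{137}^\times$ are $\pm1,\pm10,\pm37,\pm41$. No two are consecutive, so $\Fq\mid abc$. Hence $a_\Fq(E)\equiv\pm138\equiv\pm2\pmod{17}$. But the congruence and the Hasse bound give $a_\Fq(E)\in\{\pm6,\pm18\}$.
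\end{proof}

Thus $p$ is unramified in $K$, and so $a+b+c\equiv0\pmod p$.

\begin{lemma}\label{second}
Suppose that a prime $\Fp\mid p$ divides $abc$. Then $p$ is inert in $K$. If $d=17$, then $p$ is also a Wieferich prime.
\end{lemma}
\begin{proof}
The curve $E_0$ is multiplicative at $\Fp$, so $E_0[p]$ has an unramified quotient there. Therefore $E$ is ordinary at $\Fp$ and $a_\Fp(E)\equiv\pm1\pmod p$, with the plus sign exactly when $E_0$ is split. As $a_\Fp(E)$ is even, $|a_\Fp(E)|\ge p-1>2\sqrt p$. So $p$ is inert.

Let $d=17$, and say $p\mid a$. The Hasse bound leaves $a_\Fp(E)=\pm(p\pm1)$. Since $a_\Fp(E)\equiv2\pmod{12}$ and $p\equiv1\pmod 4$, we get $a_\Fp(E)=p+1$. Thus $E_0$ is a Tate curve over $K_\Fp$. From
\[
j(E_0)=2^8(c^{2p}-a^pb^p)^3/(abc)^{2p}
\]
we see that its parameter is $2^{-8}$ times a $p$th power. So $E[p]$ is locally the extension of $\Z/p$ by $\mu_p$ with class $2^{-8}\in K_\Fp^\times\otimes\F_p$.

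By uniqueness $f$ is $\sigma$-invariant, so it is the base change of a classical newform $g$ of weight $2$. The character of $g$ is trivial or is the quadratic character $\chi$ of $K$. If it were trivial, inertia at $17$ would act through $\pm1$, and $g$ or $g\otimes\chi$ would have level $2$, which is impossible. Hence $E[p]\otimes\overline\F_p$ extends to $G_\Q$ with determinant $\overline\eps\chi$, where $\eps$ denotes the cyclotomic character. The line $\mu_p$ is stable under $G_{\Q_p}$, which acts on the quotient by $1$ or $\chi$. So the extension class comes from $H^1(\Q_p,\overline\eps\chi)$, and $\sigma$ acts on it by $-1$. But $\sigma$ fixes $2^{-8}$. Thus $2$ is a $p$th power in $K_\Fp$, that is, $2^{p-1}\equiv1\pmod{p^2}$.
\end{proof}

For $\alpha\in\calO_K$ prime to $p$, put $q_p(\alpha)=(\alpha^{p^2-1}-1)/p\in\calO_K/p$. This map takes products to sums. Assume that $p$ is not a Wieferich prime, so that $q_p(2)\in\F_p^\times$. Let $\zeta$ be a primitive $p$th root of unity, and let $\sym{\cdot}{\cdot}$ be the $p$th power residue symbol of $K(\zeta)$. By Galois equivariance,
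\begin{equation}\label{fixed}
\sym\beta\alpha=1\quad\text{if $\alpha$ and $\beta$ are fixed by an automorphism that inverts $\zeta$.}
\end{equation}
We shall compare this with the formulas of Theorem~\ref{recip}.

\medskip\noindent\emph{Case $d=17$.}
By Lemma~\ref{second}, $abc$ is prime to $p$. Let $\varpi$ have norm $\pm2$ and put $u=q_p(\varpi)$, so $\Tr u=q_p(2)\ne0$. The residue field of $\varpi$ is $\F_2$, so after a permutation $\varpi\mid a$. Then \eqref{fixed} gives $\sym{\zeta^{-1}a+\zeta b}{\varpi}=\sym\zeta\varpi$. Since $(b-a)/(a+b)-1\equiv2a/c\pmod p$, Theorem~\ref{recip} gives $\Tr(ua/c)=0$. In the same way $\Tr(ua/b)=0$. The kernel of $z\mapsto\Tr(uz)$ on $\calO_K/p$ is an $\F_p$-line, so $c/b\in\F_p^\times$. Then $a/b=-1-c/b\in\F_p^\times$ too, and $\Tr u=0$, a contradiction.

\medskip\noindent\emph{Case $d=5$.}
Modulo $2$, the elements $a,b,c$ are the three elements of $\F_4^\times$. Let $(x,y,z)$ be a permutation of them with $z$ prime to $p$, and choose $w\in\calO_K$ with $y\equiv wx\pmod 2$. Then
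\[
\zeta^{-1}x+\zeta y\equiv xw^2(\zeta^{-1}w+\zeta w^\sigma)\pmod2 .
\]
The last factor is fixed by the automorphism which acts as $\sigma$ on $K$ and inverts $\zeta$. By \eqref{fixed} and Theorem~\ref{recip},
\[
0=\Tr\frac{y-x}{x+y}=\frac{2(Ny-Nx)}{N(x+y)}\quad\text{in }\F_p .
\]
This rules out an inert $p$ dividing $x$. By Lemma~\ref{second}, $abc$ is therefore prime to $p$, and $Na\equiv Nb\equiv Nc\pmod p$. Proposition~\ref{sixth} says that this cannot happen, and Theorem~\ref{main-W} follows.

\section{Cyclotomic constraints}\label{sec-cyc}

We keep the notation of the previous section and put $L=K(\zeta)$.

\begin{theorem}\label{recip}
There is a primitive $p$th root of unity $\xi$ with the following property. If $(x,y,z)$ is a permutation of $(a,b,c)$ with $z$ prime to $p$, and $\alpha\in\calO_K$ is prime to $pz$, then
\[
\sym{\zeta^{-1}x+\zeta y}{\alpha}=\xi^{\Tr\left(q_p(\alpha)\frac{y-x}{x+y}\right)},\qquad \sym\zeta\alpha=\xi^{\Tr q_p(\alpha)} .
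\]
\end{theorem}
\begin{proof}
Let $\beta$ be $\zeta^{-1}x+\zeta y$ or $\zeta$. The factors $x+\zeta^iy$ of $-z^p$ are pairwise coprime, so $(\beta)$ is the $p$th power of an ideal prime to $p\alpha$. Hence $\sym\alpha\beta=1$. By the reciprocity law, $\sym\beta\alpha$ is a product of Hilbert symbols at the places above $p$.

Let $U^i$ be the unit filtration at such a place, and identify $U^i/U^{i+1}$ with the residue field by means of $\zeta-1$. The Hilbert symbol is trivial on $U^i\times U^j$ for $i+j>p$. On $U^{p-1}/U^p\times U^1/U^2$ it is the trace form, up to a non-zero constant depending only on $p$; see \cite[Chapter VII]{FV}. Up to roots of unity of order prime to $p$, the element $\alpha$ lies in $U^{p-1}$ with class $q_p(\alpha)$, and $\beta$ lies in $U^1$ with class $(y-x)/(x+y)$ or $1$ respectively. Now multiply over the places above $p$.
\end{proof}

\begin{proposition}\label{sixth}
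Let $d=5$ and let $abc$ be prime to $p$. Then $Na,Nb,Nc$ are not all congruent modulo $p$.
\end{proposition}
\begin{proof}
Suppose they are. Then $t=-b/a\in\calO_K/p$ has $Nt=N(1-t)=1$, so $t^2-t+1=0$ and $t^\sigma=t^{-1}$. Put $n=(p-1)/2$ and let $\chi$ be the quadratic character modulo $5$.

Write $\calO_L/p=(\calO_K/p)[Z]/(Z^{p-1})$ with $\zeta=e^Z$. For $\beta\in L^\times$ prime to $p$, define $\ell_k(\beta)\in\calO_K/p$ by
\[
\beta'/\beta\equiv\sum_{k=1}^{p-2}\ell_k(\beta)Z^{k-1}/(k-1)!\pmod{Z^{p-2}}.
\]
Each $\ell_k$ is a homomorphism commuting with $\sigma$, and $\zeta\mapsto\zeta^j$ multiplies it by $j^k$. The logarithmic derivative of $1-te^Z$ is $-\sum_{j=1}^pt^je^{jZ}/(1-t^p)$. For a primitive sixth root of unity $t$ one has
\[
\frac{t^j+t^{p-j}}{1-t^p}=(t-t^{-1})g(j),
\]
where $g(j)=0$ if $3\mid 2j-p$ and $g(j)=\pm1$ otherwise. So for each of the $n-1$ odd $k$ with $3\le k\le p-2$,
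\begin{equation}\label{lk}
(1-\sigma)\ell_k(a+\zeta b)=-2(t-t^{-1})\sum_{j=1}^ng(j)j^{k-1}.
\end{equation}
Let $m$ be the number of these $k$ for which \eqref{lk} vanishes.

For a non-trivial even Dirichlet character $\psi$ modulo $p$, put $G(\psi)=\sum_{j\le n}g(j)\psi(j)$. Evaluating the Abel sum of $\sum_{j\ge1}\psi(j)(t^j-t^{-j})$ at $t=e^{\pi i/3}$ in two ways gives
\[
2G(\psi)=(1+2\psi(2))L(0,\psi\chi_{-3})\ne0 .
\]
So $\prod G(\psi)$ is a non-zero integer. Modulo a prime above $p$ its factors are the sums in \eqref{lk}, so it is divisible by $p^m$. Orthogonality gives $\sum|G(\psi)|^2\le n(n-1)$. By the inequality of the means,
\begin{equation}\label{bound1}
p^m\le n^{(n-1)/2}.
\end{equation}

Next let $S$ be the group of $\beta\in L^\times$ prime to $p$ which generate $p$th powers of ideals, taken modulo $p$th powers. It contains $a+\zeta b$, and it is an extension of $\Cl(L)[p]$ by $\calO_L^\times\otimes\F_p$. If \eqref{lk} is non-zero, then the odd character $\chi\overline\eps^{\,k}$ of $\Gal(L/\Q)$ occurs in $S$. The only odd character in the units is $\overline\eps$, so $\chi\overline\eps^{\,k}$ occurs in $\Cl(L)[p]$. Thus $p^{n-1-m}$ divides $h^-(L)/h^-(\Q(\zeta))$. By the class number formula \cite[Theorem 4.17]{Was}, this quotient is $\pm\prod_{\psi\text{ odd}}\frac12B_{1,\chi\psi}$ up to a power of $2$. Here
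\[
\tfrac12B_{1,\chi\psi}=\sum_{j=1}^nh(j)\psi(j),\qquad h(j)=\frac15\sum_{i=0}^4i\,\chi(j+ip)\in\{0,\pm1\}.
\]
The same estimate as before gives $p^{n-1-m}\le n^{n/2}$. With \eqref{bound1} this yields $(2n+1)^{n-1}\le n^{n-1/2}$, which is false for $n\ge2$.
\end{proof}

\section{Proof of Theorem~\ref{main-17}}

From now on $K=\Q(\sqrt{17})$, $\omega$ is a primitive cube root of unity, and $F=K(\omega)$. Fix isomorphisms $\overline\Q_\ell\cong\mathbb C$. We call a three-dimensional Galois representation of a CM field \emph{polarized} if $\rho^c\cong\rho^\vee\eps^{-2}$. We call it \emph{automorphic} if it is the representation $r_\ell(\pi)$ attached to a regular algebraic, conjugate self-dual, cuspidal $\pi$ on $\GL_3$ of weight zero. Weight zero means Hodge--Tate weights $0,1,2$. Such representations are pure, and satisfy local-global compatibility at all finite places \cite{Car}.

Let $V_\ell(\lambda)$ be the eigenspace of $H^2_c$ of the surface \eqref{surface} for a fixed non-trivial character of $\mu_3$ acting on $y$. For $\lambda\in K\setminus\{0,1\}$ it is a three-dimensional representation of $G_F$, whose local properties are proved in Section~\ref{sec-hyp}. Put
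\[
R(X)=X\left(\frac{X^2+6X-3}{3X^2-6X-1}\right)^4 .
\]
This is the map induced on $X=D/x^2$ by multiplication by $3$ on $y^2=x^3-Dx$. In Section~\ref{sec-aut} we prove the following.

\begin{theorem}\label{automorphy}
Let $\lambda\in K\setminus\{0,1\}$. Suppose that $\lambda\notin R(K)$ and that $v_\Fq(\lambda)\ne0$ for both primes $\Fq\mid2$. Then $V_\ell(\lambda)$ is automorphic over $F$.
\end{theorem}

Suppose that $(a,b,c)$ is a non-trivial solution of \eqref{fermat} with $p\ge5$. By Proposition~\ref{known}, $p\equiv1\pmod8$. The prime $5$ is inert in $K$, and we put $\mathcal B=\PP^1(\F_5)\cup\mu_6\subset\PP^1(\F_{25})$.

\begin{definition}
An element $\lambda\in K\setminus\{0,1\}$ is \emph{admissible} if
\begin{enumerate}
\item $p$ divides $v_\Fq(\lambda)$ and $v_\Fq(1-\lambda)$ for all $\Fq\nmid3$;
\item $v_\Fq(\lambda)\ne0$ for both $\Fq\mid2$;
\item the reduction of $\lambda$ modulo $5$ is not in $\mathcal B$.
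\end{enumerate}
\end{definition}

\begin{lemma}\label{descent}
There is an admissible $\lambda$ which is not in $R(K)$.
\end{lemma}
\begin{proof}
Each prime above $2$ divides exactly one of $a,b,c$. Permute them so that $c$ is prime to $2$, which changes $E_0$ by at most a quadratic twist. Then $\lambda=-a^p/b^p$ satisfies (1) and (2).

A point count gives $a_{(5)}(E)=2$. As $p\ge17$, the congruence between $E_0$ and $E$ forces $E_0$ to have good reduction at $5$, with trace $\pm2$. Its reduction is then ordinary, with endomorphism algebra $\Q(\sqrt{-6})$. If $\lambda$ reduced into $\mathcal B$, we would have $\lambda^5\equiv\lambda^{\pm1}$, so $j(E_0)$ would reduce into $\F_5$. The endomorphism algebra would then be $\Q(\sqrt{s^2-20})$ for an integer $s$, which it is not. So $\lambda$ is admissible.

We claim that if $\lambda=R(\mu)$ is admissible and $\mu\in K$, then $\mu$ is admissible. The map $R$ has good reduction away from $6$, and fixes $0,1,\infty$ with multipliers $81,9,81$. So at $\Fq\nmid6$, either $\mu$ and $1-\mu$ are units, or they have the same valuations as $\lambda$ and $1-\lambda$. At $\Fq\mid2$ we have $K_\Fq=\Q_2$. If $\mu=1+2w$ with $w\in\Z_2$, then $R(\mu)/\mu=\bigl((w^2+4w+1)/(3w^2-1)\bigr)^4$ is a unit, contrary to (2). So $v_\Fq(\mu)\ne0$, and then $v_\Fq(\mu)=v_\Fq(\lambda)$. Finally, modulo $5$ the map $R$ preserves $\PP^1(\F_5)$, inverts the cube roots of unity and fixes the primitive sixth roots. So $R(\mathcal B)\subset\mathcal B$, and the claim follows.

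The canonical height of $R$ satisfies $\hat h(R(\mu))=9\hat h(\mu)$. If $\hat h(\lambda)=0$, then $\lambda=1/x^2$ for a torsion point of $y^2=x^3-x$. Applying \cite[VII.3.4]{Sil} to this point and to its translate by $(0,0)$ gives $|v_\Fq(\lambda)|\le4$ for $\Fq\mid2$. So admissible elements have positive height. One of least height exists by Northcott's theorem, and it is not in $R(K)$.
\end{proof}

Fix such a $\lambda$, and write $\lambda=A_1/A_2$ with $A_1,A_2\in\calO_K$ coprime. Let $\kappa_A$ be the cubic character of $G_F$ by which $V_\ell$ is twisted when the right side of the first equation in \eqref{surface} is multiplied by $A$. The substitution $x_i\mapsto1/x_i$ shows that
\[
\rho_\ell:=V_\ell(\lambda)\otimes\kappa_{A_2}\cong V_\ell(1/\lambda)\otimes\kappa_{A_1}.
\]
Since $\kappa_A\kappa_A^c=1$ for $A\in K$, Theorem~\ref{automorphy} shows that $\rho_\ell$ is automorphic. We restrict it to $F_1=F(\sqrt{-2})$. The extension $F_1/F_1^+$ is unramified at all finite places, and the places above $3p$ split in it, because $3$ and $p$ split in $\Q(\sqrt{-2})$. Below, ``large'' means larger than an absolute constant.

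\begin{proposition}\label{local}
Let $p$ be large and let $v$ be a finite place of $F_1$.
\begin{enumerate}
\item If $v\nmid3p$, then $\rhobar_p$ is unramified at $v$.
\item If $v\mid2$, then two eigenvalues of $\rhobar_p(\Frob_v)$ have ratio $4$.
\item If $v\mid p$, then $\rhobar_p$ is Fontaine--Laffaille at $v$, with weights $0,1,2$.
\item If $v\mid3$, then inertia acts on the Weil--Deligne representation of $\rho_p$ through a group whose order divides an absolute constant $m$.
\end{enumerate}
\end{proposition}
\begin{proof}
At $v\nmid3$, the representation $\rho_p$ is an unramified twist of $V_p(t)$, where $t\in\{\lambda,1/\lambda\}$ is integral at $v$. For $v\nmid3p$, Proposition~\ref{basic}(3) shows that inertia acts through $p$th powers of unipotent integral matrices, which gives (1). At $v\mid2$ the monodromy is regular unipotent and the residue field is $\F_4$, which gives (2). Part (3) is Proposition~\ref{FL}. By local-global compatibility, (4) may be checked on $\rho_2$, and the finite subgroups of $\GL_3(\Q_2(\omega))$ have bounded order.
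\end{proof}

\begin{lemma}\label{five}
Let $v\mid5$ be a place of $F_1$. No positive power of an eigenvalue of $\rho_p(\Frob_v)$ lies in $F_1$.
\end{lemma}
\begin{proof}
We may ignore the cubic twist. The residue field is $\F_{25}=\F_5(\sqrt2)$, whose unit group is generated by $g=2+\sqrt2$. Let $\psi$ be the character with $\psi(g)=\omega$, and let $t$ be the reduction of $\lambda$. Up to complex conjugation, the trace of geometric Frobenius is
\[
s(t)=\sum_{x_1x_2x_3=t}\psi\bigl((1-x_1)(1-x_2)(1-x_3)\bigr).
\]
We have $s(t^5)=\overline{s(t)}$ and $s(1/t)=\psi(t)^{-1}s(t)$. So the sixteen elements outside $\mathcal B$ reduce to the four cases $t=g,g^2,g^3,g^7$. Now $\psi(1-g^k)=\omega^{e_k}$, where
\[
(e_1,\dots,e_{23})=(1,0,1,2,2,0,2,1,2,0,1,0,2,2,2,2,1,0,0,1,1,1,0),
\]
and the threefold convolution gives
\[
s(g)=-18-6\omega,\quad s(g^2)=21+9\omega,\quad s(g^3)=-24-27\omega,\quad s(g^7)=15-12\omega .
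\]
In every case $s=s(t)$ is divisible by $3$, is prime to $5$, and is not a real multiple of a sixth root of unity.

The eigenvalues have absolute value $25$, and $5$ is inert in $\Q(\omega)$. So their polynomial is $X^3-sX^2+25u\bar sX-25^3u$ with $u\in\mu_6$. A root in $\Q(\omega)$ would be $25z$ with $z\in\mu_6$, giving $25(z^3-u)=sz^2-u\bar sz$. Reduction modulo $3$ shows that $u=z^3$, and then $s/z$ is real, which is false. The cubic is thus irreducible over $\Q(\omega)$, and so over $F_1$. If a power of one root were in $F_1$, all three roots would have the same valuation above $5$. This valuation would be positive, contrary to $5\nmid s$.
\end{proof}

\begin{proposition}\label{irred}
For large $p$, the restriction of $\rhobar_p$ to $G_{F_1(\zeta_p)}$ is absolutely irreducible.
\end{proposition}
\begin{proof}
By Proposition~\ref{local}(3), the characters of inertia in $\rhobar_p^{\,\vee}$ above $p$ are products of fundamental characters with exponents in $\{0,1,2\}$.

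If $\rhobar_p$ is reducible on $G_{F_1}$, it has a one-dimensional constituent $\theta$, and $\theta^m$ is unramified outside $p$. Let $h$ be the class number of $F_1$, and write $v^h=(\varpi)$ for a fixed $v\mid5$. Class field theory gives
\[
\theta(\Frob_v)^{mh}\equiv\prod_{\tau\in\Gal(F_1/\Q)}\tau(\varpi)^{mn_\tau},\qquad |n_\tau|\le2,
\]
modulo a prime above $p$. The left side is the reduction of $\alpha^{mh}$, for an eigenvalue $\alpha$ of $\rho_p(\Frob_v)$. Both $\alpha^{mh}$ and the right side belong to fixed finite sets of algebraic numbers, and they are different by Lemma~\ref{five}. So $p$ is bounded.

If $\rhobar_p$ is irreducible on $G_{F_1}$ but not on $G_{F_1(\zeta_p)}$, it is isomorphic to its twist by $\overline\eps^{\,(p-1)/3}$. This twist shifts all the exponents above by $(p-1)/3$, which is impossible for $p>7$.
\end{proof}

For level lowering we use the relation $\sim$ of \cite[\S\S1.3, 1.4]{BLGGT}. It says that two local lifts lie on a common component of the lifting ring, or of the potentially crystalline lifting ring at places above the residue characteristic. We need two results.
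\begin{itemize}
\item \cite[Theorem 4.4.1]{BLGGT}. Let $p\ge11$. Let $\rhobar:G_{F_1}\to\GL_3(\overline\F_p)$ be unramified outside a finite set $S$ of places split over $F_1^+$ that contains those above $p$. Suppose that $\rhobar$ is irreducible on $G_{F_1(\zeta_p)}$ and has an automorphic lift which is potentially diagonalizable above $p$. For one place $v$ in each conjugate pair in $S$, choose a local lift $\rho_v$, potentially diagonalizable of weights $0,1,2$ if $v\mid p$. Then $\rhobar$ has an automorphic lift $r$, unramified outside $S$, with $r|_{G_v}\sim\rho_v$ for these $v$.
\item \cite[\S1]{BLL}. For $p\ge5$, every three-dimensional potentially crystalline representation with Hodge--Tate weights $0,1,2$ at all embeddings is potentially diagonalizable.
\end{itemize}

\begin{proposition}\label{lower}
There is a finite set $\Pi$, independent of $p$ and $\lambda$, of regular algebraic conjugate self-dual cuspidal representations of $\GL_3$ over $F_1$, of weight zero and unramified outside $3$, such that for large $p$ we have $\rhobar_p\cong\overline r_p(\pi)$ for some $\pi\in\Pi$.
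\end{proposition}
\begin{proof}
By base change and Proposition~\ref{irred}, $\rho_p$ is automorphic over $F_1$. It need not be crystalline above $p$, so we first change the lift. Descend to a definite unitary group in three variables \cite{Rog}. The resulting form has Iwahori-fixed vectors at $v\mid p$, since inertia acts unipotently on $\rho_2$ there. Choose three distinct characters of $(\calO_v/p^2)^\times$ of $p$-power order. Applied to the diagonal entries, they define a character of the group of matrices in $\GL_3(\calO_v)$ that are diagonal modulo $p$. This character is residually trivial, so the Deligne--Serre lemma gives a congruent eigenform of weight zero which transforms by it. It is a type for a principal series with distinct inertial characters \cite[Theorem 7.7]{Roche}. We obtain an automorphic lift of $\rhobar_p$ which is potentially crystalline, and hence potentially diagonalizable.

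Now apply the first result with $S$ the set of places above $3p$. Above $3$ take $\rho_v=\rho_p|_{G_v}$. Above $p$ take a crystalline lift of weights $0,1,2$, which exists by Proposition~\ref{local}(3) and \cite[\S2.4.1]{CHT}. The resulting $\pi$ is unramified outside $3$. The relation $\sim$ preserves the action of inertia on Weil--Deligne representations, so Proposition~\ref{local}(4) bounds the conductor of $\pi$. There are only finitely many $\pi$ of weight zero and bounded conductor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-17}]
Fix $v\mid2$. For $\pi\in\Pi$, the Frobenius eigenvalues $\alpha_1,\alpha_2,\alpha_3$ at $v$ are algebraic numbers of absolute value $4$. So $\delta_\pi=\prod_{i\ne j}(\alpha_i-4\alpha_j)$ is non-zero. If $p$ is large, Propositions~\ref{local}(2) and~\ref{lower} show that a prime above $p$ divides some $\delta_\pi$. As $\Pi$ is finite, $p$ is bounded.
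\end{proof}

\section{Hypergeometric representations of rank three}\label{sec-hyp}

Let $\chi=(\chi_1,\chi_2,\chi_3)$ be a triple of non-trivial characters of $\mu_n$, with Kummer sheaves $\mathcal L_{\chi_i}$. Let $U=\PP^1\setminus\{0,1,\infty\}$ over $\Z[\zeta_n,1/n\ell]$. Let $\calH_\ell$ be the $\ell$-adic sheaf on $U$ with fibres
\[
\calH_\ell(t)=H^2_c\Bigl(\{x_1x_2x_3=t,\ x_i\ne1\},\ \bigotimes_i\mathcal L_{\chi_i}(1-x_i)\Bigr).
\]
Let $\psi$ and $\eta$ have orders $3$ and $4$. For $n=3$ and $\chi=(\psi,\psi,\psi)$ this sheaf is $V_\ell$. For $n=12$ and $\chi=(\psi\eta,\psi\eta^2,\psi\eta^3)$ we call it $W_\ell$. A bar denotes the reduction of a lattice in the sheaf.

\begin{proposition}\label{basic}
\leavevmode
\begin{enumerate}
\item $\calH_\ell$ is lisse of rank $3$ and pure of weight $2$. Its Frobenius traces are the sums $\sum_{x_1x_2x_3=t}\prod\chi_i(1-x_i)$.
\item The local monodromy $\gamma_0$ is regular unipotent, and $\gamma_1$ is a pseudoreflection with determinant $\chi_1\chi_2\chi_3$. The monodromy $\gamma_\infty$ has characters $\chi_i^{-1}$, with one Jordan block for each distinct character.
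\item At a place $v\nmid n\ell$ where $t$ meets $s\in\{0,1,\infty\}$ with multiplicity $e$, inertia acts on $\calH_\ell(t)$ through $\gamma_s^e$.
\item If $t$ lies in a totally real field $K'$, the $\calH_\ell(t)$ form a pure, polarized, weakly compatible system over $K'(\zeta_n)$, with symmetric pairing and Hodge--Tate weights $0,1,2$.
\item The sheaves $\overline V_2$ and $\overline W_3$ are geometrically irreducible, and $\overline W_2\cong\overline V_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
The sheaf is a multiplicative convolution of three hypergeometric sheaves of rank one. Each convolution integrates a tame sheaf over $\PP^1\setminus\{0,1,t,\infty\}$, so it is lisse on $U$ by \cite[\S4.7]{KatzSE}. The rest of (1) and (2) is \cite[Theorem 8.4.2]{Katz}. Part (3) is Abhyankar's lemma.

In (4), purity identifies $\calH_\ell(t)$ with a summand of the $H^2$ of a smooth projective surface, and the pairing is $x\cup cy$. The corresponding variation of Hodge structure has types among $(2,0),(1,1),(0,2)$. Since $(\gamma_0-1)^2\ne0$, the monodromy theorem forces all three to occur.

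For (5) we argue as in \cite[\S3]{BH}. Given a proper non-zero stable subspace of the reduction, $\gamma_1$ is trivial on it or on the quotient. Then $\gamma_\infty$ has the eigenvalue $1$, so some $\chi_i$ has $\ell$-power order. This does not happen in the cases listed. Finally $\eta\equiv1$ modulo the prime above $2$, so $\overline W_2$ and $\overline V_2$ have the same Frobenius polynomials.
\end{proof}

We call a potentially semistable local representation \emph{ordinary} if it has a full stable flag with graded pieces $1,\eps^{-1},\eps^{-2}$ on an open subgroup of inertia.

\begin{lemma}\label{ordinary}
Let $t\ne0,1$ be a totally real algebraic number.
\begin{enumerate}
\item If $v\mid2$ and $v(t)\ne0$, then $V_2(t)$ is ordinary at $v$.
\item Let $v\mid\ell$ with $\ell\in\{2,3\}$, and suppose $v(t)=v(2^83^{9/2})$. Then $W_{\ell'}(t)$ is potentially unramified at $v$ for $\ell'\ne\ell$. If $W_\ell(t)$ is irreducible, it is potentially crystalline and ordinary at $v$.
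\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Theorem A]{PT}, a pure, regular, totally odd, polarized weakly compatible system becomes a sum of automorphic ones over a finite CM extension. So by \cite{Car}, after a finite extension, the Frobenius-semisimple Weil--Deligne representation at $v$ of the semisimplified system does not depend on the coefficient prime. This includes the residue characteristic of $v$. If its Frobenius slopes are $0,1,2$, the Newton and Hodge polygons agree, and the representation is ordinary.

In (1), $V_5(t)$ is a twist of the Steinberg representation at $v$, by Proposition~\ref{basic}(3). The system is then irreducible, since a proper subrepresentation would have a determinant of the wrong weight. The slopes are consecutive with sum $3$, as required.

For (2), let $\ell^{k_i}$ be the $\ell$-part of the order of $\chi_i$, and put $\varpi_i=\ell^{k_i}(1-\zeta_\ell)$. The hypothesis says that $u=t/\varpi_1\varpi_2\varpi_3$ is a unit. Setting $x_i=\varpi_iz_i$ gives the smooth model $\mathcal Y=\{z_1z_2z_3=u,\ 1-\varpi_iz_i\ne0\}$. The sheaf $\mathcal L_{\chi_i}(1-\varpi_iz_i)$ extends to a lisse sheaf on $\mathcal Y$, and reduces to the Artin--Schreier sheaf of a non-zero multiple of $z_i$. The cohomology of the special fibre is thus that of a Kloosterman sum. It has rank $3$, and $H^2_c\to H^2$ is an isomorphism \cite[Sommes trig., \S7]{Del}. By smoothness, this isomorphism factors through $H^2_c$ of the generic fibre. So $W_{\ell'}(t)$ is potentially unramified and is given by the Kloosterman sum.

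That sum has $(q-1)^2$ terms, each an $\ell$th root of unity, where $q$ is the size of the residue field. So it is an $\ell$-adic unit, and one slope is $0$. By duality another is $2$. The determinant lies in $\Z[\zeta_\ell]$ and has absolute value $q^3$, so the third slope is $1$.
\end{proof}

The next statement is the analogue of the finiteness at $p$ of the $p$-torsion of a Frey curve.

\begin{proposition}\label{FL}
Let $p$ be large, and let $\calO$ be the ring of integers of a finite unramified extension of $\Q_p(\omega)$. Let $t\in\calO\setminus\{0,1\}$, with $v(t)$ and $v(1-t)$ divisible by $p$. Then $\overline V_p(t)$ is Fontaine--Laffaille with weights $0,1,2$.
\end{proposition}
\begin{proof}
We first build a semistable model. The closure of $x_1x_2x_3=t$ in $(\PP^1)^3\times\mathbb A^1_t$ has three ordinary double points, all over $t=0$. Take a small toric resolution, and blow up the point $(1,1,1)$ over $t=1$. The fibres over $0$ and $1$ are reduced. Together with the nine horizontal divisors $\{x_i=1\}$ and $\{x_i=0,\,x_j=\infty\}$, they form a normal crossings divisor. The function $\prod(1-x_i)$ has order $\pm1$ on the horizontal components, and order $0$ or $3$ on the vertical ones.

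Normalize in the cube root of this function. The result is singular only along the sections where two horizontal divisors meet. There it is locally a constant family of cyclic quotient singularities of order $3$, and blowing up the sections resolves it. We obtain a proper semistable family $\mathcal X\to\mathbb A^1$, smooth over $U$, with an action of $\mu_3$. In a smooth fibre $\mu_3$ acts trivially on the cohomology of the boundary, so $V_p(t)=H^2(\mathcal X_t)^\psi$. For large $p$ the construction extends over $\calO$ and the cohomology is torsion free.

If $t$ and $1-t$ are units, then $\mathcal X_t$ has good reduction and we are done. Otherwise let $x$ be the coordinate $t$ or $1-t$ whose value $x_0$ is not a unit. Write $x_0=p^{pe}u$ with $e\ge1$ and $u$ a unit. Let $M$ be the $\psi$-part of the second relative logarithmic de Rham cohomology of $\mathcal X$ modulo $p$ near $x=0$, with the Frobenius lift $x\mapsto x^p$.

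We use the logarithmic form of Faltings' comparison theorem \cite[Theorems 2.6 and 6.2]{Fal}; see also \cite{LYZ}. It says that $M$ is a logarithmic Fontaine--Faltings module whose local system is dual to $\overline V_p$. Its fibre at $x_0$ is
\[
\Hom_{\mathrm{Fil},\varphi}(M,A_{\mathrm{cris}}/p),
\]
where $x$ acts on $A_{\mathrm{cris}}$ as the Teichm\"uller element $[x_0^\flat]$. An element $g$ of the Galois group acts through $A_{\mathrm{cris}}$, corrected by $\exp(k_{x_0}(g)\beta\nabla_{x\,d/dx})$. Here $k_{x_0}$ is the Kummer cocycle of $x_0$ and $\beta$ is the cyclotomic period.

Since $v(x_0)\ge p$, we have $[x_0^\flat]=0$ in $A_{\mathrm{cris}}/p$. So we may replace $M$ by $M/xM$, and $\nabla_{x\,d/dx}$ by its nilpotent residue $\mathcal N$. The action then depends only on $k_{x_0}$ modulo $p$, which we may take to be $k_u$. The same formulas now describe the fibre at $x=u$ of the module $(M/xM)[x^{\pm1}]$ with connection $d+\mathcal N\,dx/x$. This is a Fontaine--Faltings module on $\mathbb G_m$, with the same filtration jumps $0,1,2$. Its fibre at the integral point $u$ is Fontaine--Laffaille.
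\end{proof}

\section{Automorphy using a $2$--$3$ switch}\label{sec-aut}

We now prove Theorem~\ref{automorphy}. With $\lambda$ as in that theorem, put $D=\lambda(1-\lambda)^2$ and
\[
C:y^2=x^3-Dx,\qquad P=(1-\lambda,(1-\lambda)^2),\qquad h(x,y)=D/x^2,\qquad \phi(Q)=h(P+3Q).
\]
Then $\phi:C\to\PP^1$ is defined over $K$, and $\phi(O)=\lambda$. Let $M=K([3]^{-1}P)$.

\begin{lemma}\label{mod2}
\leavevmode
\begin{enumerate}
\item If $Q\in C(K')$ and $\phi(Q)\ne0,1,\infty$, then $\overline V_2(\phi(Q))$ is a twist of $\overline V_2(\lambda)$ over $K'(\omega)$.
\item The projective representation of $\overline V_2(\lambda)$ cuts out $M/F$.
\item If $K'\supset K(\sqrt3)$ is totally real, then $\Gal(MK'/K')$ is generated by complex conjugations. The projective image of $G_{K'(\omega)}$ is $T\rtimes\mu_4$, where $T=\Z[i]/3$ acts irreducibly on $\overline V_2(\lambda)$.
\end{enumerate}
\end{lemma}
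\begin{proof}
In $\PGL_3(\overline\F_2)$ the orders of $\gamma_0,\gamma_1,\gamma_\infty$ divide $4,2,4$. So the projective geometric monodromy group $G$ of $\overline V_2$ is a quotient of the triangle group $\Z[i]\rtimes\mu_4$. By Proposition~\ref{basic}(5) and Clifford's theorem, the image $T$ of $\Z[i]$ acts irreducibly. An irreducible abelian subgroup of $\PGL_3$ is isomorphic to $(\Z/3)^2$. Hence $T=\Z[i]/3$ and $G=T\rtimes\mu_4$.

Geometrically $h$ is the quotient by $\mu_4$, so the cover with group $G$ is $\phi$. The projectivization of $\phi^*\overline V_2$ is therefore constant, which proves (1). The centralizer of $G$ in $\PGL_3$ embeds in $\Hom(G,\mu_3)=1$. So the field in (2) is the field of definition over $F$ of the deck transformations of $\phi$. These are the maps $Q\mapsto uQ+S$ with $u\in\mu_4$ and $3S=(u-1)P$, and (2) follows.

The group $G_K$ acts on $C[3]\cong\F_9$ through the semilinear group $\Gamma=\F_9^\times\rtimes\Z/2$. The Frattini subgroup of $\Gamma$ is $\mu_4$, and the map to $\Gamma/\mu_4$ cuts out $K(i,\omega)$, which has degree $4$ over $K$. So $G_K$ surjects onto $\Gamma$, and the subgroup $\Gal(M/K)$ of $C[3]\rtimes\Gamma$ is either the whole group or a $2$-group. A $2$-group would fix one of the nine points $P_1$ with $3P_1=P$, giving $\lambda=R(h(P_1))\in R(K)$. So it is the whole group.

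A complex conjugation acts on $\F_9$ by $z\mapsto u\bar z$ with $u\in\mu_4$. Its conjugates generate $C[3]\rtimes(\mu_4\rtimes\Z/2)=\Gal(M/K(\sqrt3))$. Every complex conjugation lies in $G_{K'}$, which gives (3).
\end{proof}

\begin{lemma}\label{point}
There are a totally real field $K'\supset K(\sqrt3)$, with solvable Galois closure over $K$, and a point $Q\in C(K')$, such that $t=\phi(Q)$ has the following properties.
\begin{enumerate}
\item $v(t)=v(2^83^{9/2})$ at every place $v\mid6$ of $K'$.
\item The polynomial $3Z^4-4Z^3+t$ has Galois group $S_4$ over $K'(\omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $C$ as a plane cubic so that $Q_1,Q_2,Q_3$ are collinear exactly when their sum is $-P$. Let $v\mid6$. Over $\overline K_v$, identify $C$ with $y^2=x^3-x$. A point of the formal group with parameter $z$ has $v(h)=4v(z)$. So there are distinct points $P_1,P_2,P_3$ with sum $O$ such that each $h(P_j)$ has the valuation in (1): take the first two parameters of the required valuation, with a ratio that has general residue. Choose $Q_1,Q_2$ with $P+3Q_j=P_j$. The third point $Q_3$ on the line through them satisfies $P+3Q_3=P_3$.

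Choose a solvable totally real extension $K_1/K$, containing $\sqrt3$, such that these lines are defined over its completions above $6$ \cite[Lemma 4.1.2]{CHT}. Consider the $K_1$-lines which are close to them at the places above $6$, and which meet $C$ in three distinct real points at each real place. These are non-empty open conditions. A point $Q$ of $C$ on such a line generates a totally real extension $K'/K_1$ of degree at most $3$, and satisfies (1).

The Galois closure of $Z\mapsto4Z^3-3Z^4$ is an $S_4$-cover with ramification $3,2,4$ over $0,1,\infty$. Its only subcover that is Galois of prime degree is quadratic and unramified at $0$. The only quadratic subcover of $\phi$ is ramified at $0$. So the pullback $Y\to C$ of the $S_4$-cover is geometrically irreducible. The pairs consisting of a point of $Y$ and a line through its image form a geometrically irreducible cover of the dual plane, of degree $72$. By Hilbert's theorem with weak approximation \cite{Eke}, one of our lines has a fibre which is irreducible over $K_1(\omega)$. This gives (2).
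\end{proof}

Fix $K'$ and $t$ as in the lemma. At the prime $3$ we use \cite[Theorem 5.1]{Th17}, which allows the CM field $L$ to contain $\omega$ and the prime to divide the rank. In our case it says the following. Let $\rho:G_L\to\GL_3(\overline\Q_3)$ be polarized and almost everywhere unramified. Suppose that $H=\rhobar(G_{L(\omega)})$ is adequate: its semisimple elements span the matrix algebra $\ad$, and $H^1(H,\overline\F_3)=H^1(H,\ad/\overline\F_3)=0$. If $\rhobar$ has an automorphic lift $r$ with $r|_{G_v}\sim\rho|_{G_v}$ at all finite places, then $\rho$ is automorphic.

\begin{proposition}\label{three}
After replacing $K'$ by a solvable totally real extension, $W_3(t)$ is automorphic over $F'=K'(\omega)$.
\end{proposition}
\begin{proof}
In $\overline W_3$ the elements $\gamma_0,\gamma_1,\gamma_\infty$ have orders dividing $3,2,4$. So the projective geometric monodromy group is a quotient of $S_4$, and by irreducibility it is $S_4$. This group is its own normalizer in $\PGL_3(\overline\F_3)$. Hence the projective arithmetic monodromy is that of the quartic in Lemma~\ref{point}.

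The quartic has at most two real roots at each real place. By Tate's lifting theorem and the Langlands--Tunnell theorem, the map $G_{K'}\to S_4=\PGL_2(\F_3)$ therefore lifts to a totally odd modular representation $\bar r:G_{K'}\to\GL_2(\overline\F_3)$. The group $S_4$ has only one irreducible projective representation of dimension $3$ in characteristic $3$. So $\overline W_3(t)\cong\ad^0\bar r\otimes\bar\theta$ on $G_{F'}$ for some character $\bar\theta$. As $\ad^0\bar r$ has no non-trivial self-twist, $\bar\theta\bar\theta^c=1$. Let $\theta$ be the Teichm\"uller lift of $\bar\theta$.

The image $H$ of $G_{F'}$ is a central extension of $S_4$ by a group of order prime to $3$. So $H^1(H,\overline\F_3)=H^2(H,\overline\F_3)=0$. The module $\ad^0\bar r$ is the Steinberg module up to twist, so it is projective. Hence $\ad$ is projective and $H^1(H,\ad/\overline\F_3)=0$. In the monomial model, the $2$-elements of $S_4$ span all matrices. Thus $H$ is adequate.

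We now make solvable totally real extensions with prescribed completions, chosen so that $H$ does not change. Let $\Sigma$ be the set of places $v\nmid6$ with $v(t)>0$. Arrange that $\bar r$ is everywhere unramified, and that $\bar r$ and $\overline\eps$ are trivial at $\Sigma$ and above $3$. Then $\bar r$ has local lifts of determinant $\eps$ which are Steinberg at $\Sigma$ and equal to $\eps\oplus1$ above $3$. A modular $\bar r$ which is irreducible on $G_{K'(\omega)}$ has a modular lift with the types and ordinarity of such local lifts \cite[Th\'eor\`eme 3.2.2]{BD}. So $\bar r$ comes from a Hilbert newform $g$ of weight $2$ which is Steinberg at $\Sigma$, unramified elsewhere, and ordinary above $3$. By the Gelbart--Jacquet lift and base change, $r=\ad^0\rho_g\otimes\theta\eps^{-1}$ is an automorphic lift of $\overline W_3(t)$.

By Proposition~\ref{basic}(3) and Lemma~\ref{ordinary}(2), after one more extension $r$ and $W_3(t)$ have the same local shape. Outside $\Sigma$ and $3$ both are unramified. At $\Sigma$ both are residually trivial unramified twists of the Steinberg representation, and such lifts lie on one component \cite[\S3.3.4]{Th15}. Above $3$ both are residually trivial, crystalline and ordinary, so both are connected to $1\oplus\eps^{-1}\oplus\eps^{-2}$ \cite[\S1.4]{BLGGT}. Thorne's theorem now applies.
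\end{proof}

At the prime $2$ the residual image has a quotient of order two, so it is not adequate. We need a variant of the ordinary lifting theorem of Boxer, Calegari, Gee and Pilloni.

\begin{theorem}\label{two}
Let $L$ be a CM field containing $i$. Let $\rho:G_L\to\GL_3(\overline\Q_2)$ be polarized, almost everywhere unramified, and ordinary above $2$. Suppose that $\rhobar\cong\overline r_2(\pi)$ with $\pi$ ordinary above $2$. Let $L'/L$ be cut out by the projective representation of $\rhobar$, and assume that
\begin{enumerate}
\item $\Gal(L'/L)$ has a normal subgroup $T\cong(\Z/3)^2$ which acts irreducibly;
\item $\Gal(L'/L^+)$ is generated by complex conjugations.
\end{enumerate}
Then $\rho$ is automorphic.
\end{theorem}
\begin{proof}
Let $k$ be the residual coefficient field and $H=\rhobar(G_L)$. In \cite[Theorem 5.7.14]{BCGP} this is proved with (1) and (2) replaced by the following hypotheses: $H$ contains a regular semisimple element, its semisimple elements span $\ad$, and $H^1(H,k)=H^1(H,\ad)=0$. The preimage of $T$ in $H$ has odd order and is irreducible, so it supplies the first two. The vanishing of cohomology serves only to produce Taylor--Wiles primes, as in \cite[Proposition 2.21]{Th17}. We carry out that step under (1) and (2), and the rest of the proof is unchanged. Note that (1) and (2) persist over every CM extension of $L$, so the preliminary base changes do no harm.

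The polarization extends $\ad$ to a self-dual $G_{L^+}$-module, and $\ad=k\oplus\ad^0$ since the rank is odd. The dual Selmer group consists of classes in $H^1(L^+,\ad)$ which are trivial at the real places. It contains the line in $H^1(L^+,k)$ given by the cyclotomic $\Z_2$-extension. This line is not to be killed, because $H^0(L^+,\ad)=k$ offsets it in the Euler characteristic formula. Put $L_n=L(\zeta_{2^n})$ with $n$ large. We must show that for each class $\varphi$ outside the line there is $g\in G_{L_n}$ such that $\rhobar(g)$ is semisimple and has an eigenprojection $e$ with $\tr(e\varphi(g))\ne0$. The primes are then chosen by Chebotarev's theorem, each lowering the dimension by one.

Since $i\in L$, the field $L_n^+$ is a layer of the cyclotomic $\Z_2$-extension of $L^+$. By (2),
\[
\Gal(L'L_n/L^+)=\Gal(L'/L^+)\times\Gal(L_n^+/L^+).
\]
Suppose $\varphi$ is inflated from this group. The group $T$ has odd order and no invariants on $\ad^0$. By inflation-restriction, the $\ad^0$-component of $\varphi$ vanishes. The $k$-component is a homomorphism which kills every complex conjugation. By (2) it factors through $\Gal(L_n^+/L^+)$, so $\varphi$ lies in the excluded line.

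Hence $\varphi(\tau)\ne0$ for some $\tau\in G_{L'L_n}$. The preimage of $T$ spans $\ad$. So there is $g_0\in G_{L_n}$, mapping into $T$, such that $\rhobar(g_0)$ has an eigenprojection $e$ with $\tr(e\varphi(\tau))\ne0$. Now $\rhobar(\tau)$ is scalar and $\varphi(\tau g_0)=\varphi(\tau)+\varphi(g_0)$. So one of $g_0$ and $\tau g_0$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{automorphy}]
Take $K'$ as in Proposition~\ref{three}. Let $L^+$ be its Galois closure over $K$, and put $L=L^+(\omega)$. Then $L/F$ is solvable and $i\in L$. By Proposition~\ref{basic}(5) and Lemma~\ref{mod2}, we have $\overline V_2(\lambda)\cong\overline W_2(t)\otimes\bar\nu$ on $G_L$ for some character $\bar\nu$, and this representation is irreducible. It has no non-trivial self-twist, because $\Hom(T\rtimes\mu_4,\mu_3)=1$. So $\bar\nu\bar\nu^c=1$.

Let $\nu$ be the Teichm\"uller lift of $\bar\nu$. By Proposition~\ref{three}, compatibility and base change, $W_2(t)\otimes\nu=r_2(\pi)$ is automorphic over $L$. It is potentially crystalline and ordinary above $2$ by Lemma~\ref{ordinary}(2), so $\pi$ is ordinary \cite[\S2.1]{BLGGT}. By Lemma~\ref{ordinary}(1), $V_2(\lambda)$ is ordinary as well. Lemma~\ref{mod2}(3) gives the two remaining hypotheses of Theorem~\ref{two}. Hence $V_2(\lambda)$ is automorphic over $L$, and by solvable descent \cite[Lemma 2.2.2]{BLGGT} it is automorphic over $F$. Compatibility gives the result for all $\ell$.
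\end{proof}

\section{The remaining exponents}

Over $\Q(\sqrt{17})$, a prime $p\ge5$ for which Fermat's Last Theorem fails must be a Wieferich prime with $p\equiv1\pmod8$ and $6.7\times10^{15}<p\le B$. To close this finite range by our method one would compute the numbers $\delta_\pi$, and make explicit the bounds in Propositions~\ref{irred} and~\ref{FL}. We have not done so.

Over $\Q(\sqrt5)$, such a prime must be a Wieferich prime above $6.7\times10^{15}$ lying outside the classes treated in \cite{CES}. We do not prove that there are only finitely many. The argument for Theorem~\ref{main-17} does not apply, because $2\nmid abc$ and because the golden ratio is a unit $\lambda$ for which $1-\lambda$ is also a unit. This $\lambda$ gives a representation $V_\ell(\lambda)$ unramified outside $3\ell$, so it obstructs the method in rank three as it does in rank two.

\begin{thebibliography}{99}

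\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).

\bibitem{BLL} R. Bartlett, B. V. Le Hung and B. Levin, Resolutions of spaces of crystalline representations and modularity, with an appendix by A. Dotto, arXiv:2604.17466.

\bibitem{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989).

\bibitem{BCGP} G. Boxer, F. Calegari, T. Gee and V. Pilloni, Modularity theorems for abelian surfaces, arXiv:2502.20645.

\bibitem{BD} C. Breuil and F. Diamond, Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).

\bibitem{Car} A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, \emph{Duke Math. J.} 161 (2012); Monodromy and local-global compatibility for $l=p$, \emph{Algebra Number Theory} 8 (2014).

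\bibitem{CES} I. Chen, A. Efemwonkieke and D. Sun, Fermat's Last Theorem over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$, \emph{Canad. J. Math.}, published online 2022; arXiv:2203.07870.

\bibitem{CHT} L. Clozel, M. Harris and R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, \emph{Publ. Math. IH\'ES} 108 (2008).

\bibitem{Dar} H. Darmon, Rigid local systems, Hilbert modular forms, and Fermat's last theorem, \emph{Duke Math. J.} 102 (2000).

\bibitem{Del} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{DK} F. Dorais and D. Klyve, A Wieferich prime search up to $6.7\times10^{15}$, \emph{J. Integer Seq.} 14 (2011).

\bibitem{Eke} T. Ekedahl, An effective version of Hilbert's irreducibility theorem, in \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989}, Birkh\"auser, 1990.

\bibitem{Fal} G. Faltings, Crystalline cohomology and $p$-adic Galois-representations, in \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins Univ. Press, 1989.

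\bibitem{FV} I. Fesenko and S. Vostokov, \emph{Local fields and their extensions}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem{FK} N. Freitas and A. Kraus, Asymptotic Fermat over almost all real quadratic fields, arXiv:2612.28053.

\bibitem{FS1} N. Freitas and S. Siksek, Fermat's last theorem over some small real quadratic fields, \emph{Algebra Number Theory} 9 (2015).

\bibitem{FS2} N. Freitas and S. Siksek, The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields, \emph{Compos. Math.} 151 (2015).

\bibitem{HSBT} M. Harris, N. Shepherd-Barron and R. Taylor, A family of Calabi--Yau varieties and potential automorphy, \emph{Ann. of Math.} 171 (2010).

\bibitem{KatzSE} N. Katz, \emph{Sommes exponentielles}, Ast\'erisque 79, 1980.

\bibitem{Katz} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, 1990.

\bibitem{Kraus} A. Kraus, Sur le th\'eor\`eme de Fermat sur $\Q(\sqrt5)$, \emph{Ann. Math. Qu\'e.} 39 (2015).

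\bibitem{LYZ} Z. Liu, J. Yang and K. Zuo, Logarithmic crystalline representations, arXiv:2504.14246.

\bibitem{PT} S. Patrikis and R. Taylor, Automorphy and irreducibility of some $l$-adic representations, \emph{Compos. Math.} 151 (2015).

\bibitem{Rib} P. Ribenboim, \emph{13 lectures on Fermat's Last Theorem}, Springer, 1979.

\bibitem{Roche} A. Roche, Types and Hecke algebras for principal series representations of split reductive $p$-adic groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 31 (1998).

\bibitem{Rog} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Stud. 123, 1990.

\bibitem{Sil} J. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.

\bibitem{TW} R. Taylor and A. Wiles, Ring-theoretic properties of certain Hecke algebras, \emph{Ann. of Math.} 141 (1995).

\bibitem{Th15} J. Thorne, Automorphy lifting for residually reducible $l$-adic Galois representations, \emph{J. Amer. Math. Soc.} 28 (2015).

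\bibitem{Th17} J. Thorne, A $2$-adic automorphy lifting theorem for unitary groups over CM fields, \emph{Math. Z.} 285 (2017).

\bibitem{Was} L. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\bibitem{Wiles} A. Wiles, Modular elliptic curves and Fermat's Last Theorem, \emph{Ann. of Math.} 141 (1995).

\end{thebibliography}
\end{document}
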